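\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Fqt}{\mathbf{F}_q^{\times}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{A short proof of a stronger bound for periodic twists of
$\GL_3$ cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kowalski, Lin, Michel and Sawin bounded sums of length $X$ of $\GL_3$
Hecke eigenvalues, twisted by a function of prime period $q$ with bounded
Fourier transform, by $q^{2/9+\eps}X^{5/6}$. We give a short proof by a
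large values argument, using only Voronoi summation, the Rankin--Selberg
bound and Weil's bound for Kloosterman sums. The proof gives the stronger
bound $q^{1/3+\eps}X^{3/4}$. In particular,
$L(\varphi\otimes\chi,\frac12)\ll q^{3/4-1/24+\eps}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\varphi$ be a cuspidal Hecke eigenform for $\SL_3(\Zz)$ with
normalized coefficients $\lambda(m,n)$. Let $q$ be a prime, let $Z\ge1$,
and let $V$ be a smooth function with
\begin{equation}\label{V}
 \operatorname{supp}V\subset(1,2),\qquad V^{(i)}\ll_i Z^i\quad(i\ge0).
\end{equation}
Write $e(x)=e^{2\pi ix}$. For a $q$-periodic function
$K\colon\Zz\to\Cc$, put
\[
 S_V(K,X)=\sum_{n\ge1}\lambda(1,n)K(n)V\Bigl(\frac nX\Bigr),\qquad
 \widehat K(a)=\frac1{\sqrt q}\sum_{x\bmod q}K(x)e\Bigl(\frac{ax}q\Bigr).
\]
Implied constants may depend on $\varphi$, on $\eps>0$ and on the
constants in \eqref{V}.

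\subsection*{Known results}
The main theorem of Kowalski, Lin, Michel and Sawin \cite{KLMS} is
\begin{equation}\label{old}
 S_V(K,X)\ll\|\widehat K\|_\infty Z^{10/9}q^{2/9+\eps}X^{5/6}
 \qquad\text{for}\quad Z^{2/3}q^{4/3}\le X\le Z^{-2}q^2 .
\end{equation}
When $K$ is a Dirichlet character $\chi$, such estimates give subconvex
bounds $L(\varphi\otimes\chi,\frac12)\ll q^{3/4-\theta+\eps}$. The first
of these, for general $\varphi$, are due to Munshi \cite{Mu1,Mu2}, who
reached $\theta=1/308$. Holowinsky and Nelson \cite{HN} greatly
simplified his argument and obtained $\theta=1/36$. Their method is the
simplest previous one that I know of. It is the method of \cite{KLMS}, of
Lin's hybrid bound \cite{Lin}, and of Berta's recent extension to number
fields \cite{Be}. For characters, Sharma \cite{Sh} obtained $\theta=1/32$
by a longer argument on $\GL_3\times\GL_2$. For self-dual $\varphi$ and
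quadratic $\chi$, Blomer \cite{Bl} obtained $\theta=1/8$.

\subsection*{What is new}
We give a simpler proof of \eqref{old}, which also improves it. Put
\[
 F(\alpha)=\sum_{n\ge1}\lambda(1,n)e(n\alpha)V\Bigl(\frac nX\Bigr).
\]

\begin{theorem}\label{main}
Let $q$ be prime, $q^{4/3}\le X\le q^2$ and $1\le Z\le q^{1/4}$. Then
\begin{equation}\label{L1}
 \sum_{a\bmod q}|F(a/q)|\ll Zq^{5/6+\eps}X^{3/4}.
\end{equation}
Consequently, for every $q$-periodic function $K$,
\begin{equation}\label{new}
 S_V(K,X)\ll\|\widehat K\|_\infty\, Zq^{1/3+\eps}X^{3/4}.
\end{equation}
\end{theorem}

The bound \eqref{new} follows from \eqref{L1} because
$S_V(K,X)=q^{-1/2}\sum_a\widehat K(a)F(-a/q)$. It contains \eqref{old} in
full. Indeed, the hypothesis of \eqref{old} forces $q^{4/3}\le X\le q^2$
and $Z\le q^{1/4}$, and then
\[
 \frac{Zq^{1/3}X^{3/4}}{Z^{10/9}q^{2/9}X^{5/6}}
 =Z^{-1/9}\Bigl(\frac{q^{4/3}}X\Bigr)^{1/12}\le1 .
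\]

\begin{corollary}\label{cor}
If $\chi$ is a primitive character modulo a prime $q$ and $\Re s=1/2$,
then $L(\varphi\otimes\chi,s)\ll_s q^{3/4-1/24+\eps}$.
\end{corollary}

The proof of \eqref{L1} combines two facts.
\begin{itemize}
\item $F$ cannot be large near many fractions whose denominators are
small and share a large factor. This is a large sieve inequality
(Proposition~\ref{prop}).
\item Every large set of points $a/q$ has many elements near such a
family of fractions. This is an elementary count (Lemma~\ref{dilate}).
\end{itemize}
Applied to the $k$ points $a/q$ where $|F|$ is largest, they bound the
$k$-th largest value by $Zq^{5/6+\eps}X^{3/4}/k$. We then sum over $k$.

\subsection*{Comparison and credit}
In \cite{KLMS}, following \cite{HN}, the function $K$ is placed in an
amplified family, $S_V(K,X)$ is written as a difference
$\mathcal F-\mathcal O$, and the two automorphic sums are estimated
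separately. Here $K$ disappears at the outset, and positivity replaces
that identity by the pigeonhole principle. There is then no term
$\mathcal O$ to balance against $\mathcal F$, and the parameters can
depend on $k$. This is the source of the better exponent.

The technical work shrinks as well. We need no derivative bounds or
asymptotics for the Voronoi transform, no dyadic partitions, no auxiliary
primes, and no separate treatment of non-coprime variables. The three
Poisson summations of \cite{KLMS} are replaced by two geometric series.
The correlation bound that \cite{KLMS} imports from
\cite[Appendix A]{HN} is proved there by $p$-adic stationary phase. We
prove the version we need (Lemma~\ref{corr}) for all moduli at once, by a
change of variables.

Two ideas are taken from \cite{HN}, which builds on \cite{Mu1,Mu2}. One
is to write residues modulo $q$ as $p/(rl)$ and to hold $r$ fixed while
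$p$ and $l$ vary. The other is the divisor bound count in the proof of
Lemma~\ref{dilate}. Bounding $F(\alpha)$ by rational approximation and
Voronoi summation goes back to Miller \cite{Mi}. Studying large values by
duality is a classical idea of Hal\'asz and Montgomery, and duality was
used for $\GL_3$ in the $t$-aspect in \cite{ALM}.

\section{The three standard inputs}

We write $A\prec B$ if $A\ll q^\eps B$ for every $\eps>0$. A bar on a
residue denotes its inverse, $\tau$ is the divisor function, and
$[c_1,c_2]$ is the least common multiple.

\subsection*{Weil's bound}
Let $S(u,v;c)=\sum_{x\bmod c}^*e((u\bar x+vx)/c)$, the sum being over
units. By \cite[Corollary 11.12]{IK},
\begin{equation}\label{weil}
 |S(u,v;c)|\le\tau(c)\sqrt c\qquad\text{if }(u,c)=1 .
\end{equation}
The same bound holds if $x$ is restricted to a class $x_0$ modulo a
divisor $c'$ of $c$, since the restricted sum is the average over
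$j\bmod c'$ of $e(-jx_0/c')S(u,v+jc/c';c)$.

\subsection*{The Rankin--Selberg bound}
We have $\sum_{n\le x}|\lambda(1,n)|^2\ll x^{1+\eps}$, as well as
$|\lambda(n,1)|=|\lambda(1,n)|$ and the Hecke relation
$\lambda(n,m)=\sum_{d\mid(m,n)}\mu(d)\lambda(n/d,1)\lambda(1,m/d)$; see
\cite{Go,Mo}. By Cauchy--Schwarz, $F(\alpha)\ll X^{1+\eps}$ and
\begin{equation}\label{RS}
 \sum_{m,n\le x}\frac{|\lambda(n,m)|^2}{mn}
 \ll x^{\eps}\sum_{d\ge1}\frac1{d^2}
 \Bigl(\sum_{n\le x}\frac{|\lambda(1,n)|^2}n\Bigr)^2\ll x^{3\eps}.
\end{equation}

\subsection*{Voronoi summation}
Let $(b,c)=1$, let $W$ be smooth and supported in $(1,2)$, and put
$\widetilde W(s)=\int W(x)x^{-s}\,dx$. By \cite[Theorem 1.18]{MS} (see
\cite[\S2.3]{HN} for this normalization),
\begin{equation}\label{vor}
 \sum_{n\ge1}\lambda(1,n)e\Bigl(\frac{bn}c\Bigr)W\Bigl(\frac nX\Bigr)
 =c\sum_\pm\sum_{m\mid c}\sum_{n\ge1}\frac{\lambda(n,m)}{mn}
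 S\Bigl(\pm\bar b,n;\frac cm\Bigr)I_\pm\Bigl(\frac{m^2nX}{c^3}\Bigr),
\end{equation}
where
\[
 I_\pm(y)=\frac1{2\pi i}\int_{\Re s=\sigma}
 y^{1-s}G_\pm(s)\widetilde W(s)\,ds\qquad\text{for any }\sigma\ge\tfrac12 .
\]
The functions $G_\pm$ are fixed linear combinations of
\[
 \pi^{-3s}\prod_{j=1}^3
 \frac{\Gamma((s+\nu+\mu_j)/2)}{\Gamma((1-s+\nu-\mu_j)/2)}
 \qquad(\nu=0,1),
\]
where the archimedean parameters satisfy $\sum\mu_j=0$ and
$|\Re\mu_j|<1/2$ (even $|\Re\mu_j|\le5/14$, by \cite{KS}). So $G_\pm$ is
holomorphic for $\Re s\ge1/2$, and Stirling's formula gives
\begin{equation}\label{G}
 G_\pm(\sigma+it)\ll_\sigma(1+|t|)^{3\sigma-3/2}\qquad(\sigma\ge\tfrac12).
\end{equation}
We use nothing else about $G_\pm$.

\section{A large sieve inequality}

\begin{lemma}\label{corr}
Let $u_1/c_1$ and $u_2/c_2$ be reduced fractions and let $h\in\Zz$. Put
$g=(c_1,c_2)$, $d=(h,g)$ and
\[
 T(h)=\sum e\Bigl(\frac{u_1\bar x_1}{c_1}-\frac{u_2\bar x_2}{c_2}\Bigr),
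\]
where the sum is over units $x_i\bmod c_i$ with
$x_1/c_1-x_2/c_2\equiv h/[c_1,c_2]\pmod 1$. Then
$|T(h)|\le\tau(g)\tau(dg)\sqrt{dg}$.
\end{lemma}

\begin{proof}
Write $c_i=gl_i$. We may assume that the sum is not empty. Fix one pair
$(x_1,x_2)$ in it, so that $l_2x_1-l_1x_2\equiv h\pmod g$, and put
$\kappa_i=l_i\bar x_i$. The pairs in the sum are then given by
\[
 x_i'=x_i+l_it\equiv x_i(1+\kappa_it)\pmod{c_i},
\]
where $t\bmod g$ is such that both $1+\kappa_it$ are coprime to $g$. The
inverse of $x_i'$ modulo $c_i$ is $\bar x_i-l_i\bar x_i^2w_i$, where
$w_i=t/(1+\kappa_it)\in\Zz/g\Zz$. Hence
\[
 |T(h)|=\Bigl|\sum_te\Bigl(\frac{v_1w_1-v_2w_2}g\Bigr)\Bigr|,
 \qquad v_i=-u_i\bar x_i^2,\quad (v_i,g)=1 .
\]
Take $w=w_1$ as the new variable, so that $t=w/(1-\kappa_1w)$. With
$\kappa=\kappa_2-\kappa_1$ we have
$1+\kappa_2t=(1+\kappa_1t)(1+\kappa w)$. So $w_2=w/(1+\kappa w)$, and $w$
runs over the classes modulo $g$ for which $1-\kappa_1w$ and $1+\kappa w$
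are units. Since $\kappa x_1x_2\equiv h\pmod g$, we have $(\kappa,g)=d$.
Rescaling $w$ by a unit multiplies $v_1,v_2,\kappa_1,\kappa$ by that
unit, so we may assume that $\kappa=d$.

Now put $y=1+dw$, which is a unit modulo $dg$. Then $dw_1\equiv y-1$ and
$dw_2\equiv1-\bar y\pmod{dg}$, so
\[
 |T(h)|=\Bigl|\sum_ye\Bigl(\frac{v_1y+v_2\bar y}{dg}\Bigr)\Bigr|,
\]
summed over the units $y=1+dw\bmod dg$ with $(1-\kappa_1w,g)=1$. Remove
the last condition by M\"obius inversion. For each $f\mid g$, the
condition $f\mid1-\kappa_1w$ either has no solution or restricts $y$ to
one class modulo $df$. Each of the resulting sums is at most
$\tau(dg)\sqrt{dg}$ in absolute value, by the remark after \eqref{weil}.
\end{proof}

\begin{lemma}\label{sieve}
Let $u_1/c_1,\dots,u_J/c_J$ be reduced fractions, distinct modulo $1$,
with $[c_i,c_j]\le D$ for all $i,j$. For $N>0$ and any complex numbers
$\xi_n$,
\[
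 \sum_{j\le J}\frac1{c_j}\Bigl|\sum_{n\le N}\xi_nS(u_j,n;c_j)\Bigr|^2
 \ll\bigl(N+JD^{1/2+\eps}\bigr)\sum_{n\le N}|\xi_n|^2 .
\]
\end{lemma}

\begin{proof}
By duality it suffices to bound, for $\sum|z_j|^2=1$, the quantity
\[
 \sum_{n\le N}\Bigl|\sum_j\frac{z_j}{\sqrt{c_j}}S(u_j,n;c_j)\Bigr|^2
 =\sum_{i,j}\frac{z_i\overline{z_j}}{\sqrt{c_ic_j}}
 \sum_{h\bmod[c_i,c_j]}T_{ij}(h)
 \sum_{n\le N}e\Bigl(\frac{nh}{[c_i,c_j]}\Bigr),
\]
where $T_{ij}$ is the sum of Lemma~\ref{corr} for $u_i/c_i$ and
$u_j/c_j$. The sum $T_{ij}(0)$ is empty unless $c_i=c_j$. So the terms
with $h=0$ contribute
\[
 \lfloor N\rfloor\sum_c\frac1c\ \sideset{}{^*}\sum_{x\bmod c}
 \Bigl|\sum_{j:\,c_j=c}z_je\Bigl(\frac{u_j\bar x}c\Bigr)\Bigr|^2\le N,
\]
by Parseval's identity modulo $c$. For the other terms write
$g=(c_i,c_j)$ and $Q=[c_i,c_j]$, and take $0<|h|\le Q/2$. The geometric
series over $n$ is $O(Q/|h|)$. By Lemma~\ref{corr} these terms contribute
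\[
 \ll\sum_{i,j}\frac{|z_iz_j|}{\sqrt{gQ}}\,g^{1/2+\eps}\,Q
 \sum_{1\le h\le Q}\frac{(h,g)^{1/2}}h
 \ll D^{1/2+2\eps}\sum_{i,j}|z_iz_j|\le JD^{1/2+2\eps}.\qedhere
\]
\end{proof}

Voronoi summation transfers this inequality to $F$.

\begin{proposition}\label{prop}
Let $1\le C,D,X,Z\le q^2$. Let $b_1/c_1,\dots,b_J/c_J$ be reduced
fractions, distinct modulo $1$, with $c_j\le C$ and $[c_i,c_j]\le D$ for
all $i,j$. If $\alpha_j\in\Rr$ and $|\alpha_j-b_j/c_j|\le Z/X$ for all
$j$, then
\[
 \sum_{j\le J}|F(\alpha_j)|^2\prec Z^4C^3+JZXD^{1/2}.
\]
\end{proposition}

\begin{proof}
The value $F(\alpha_j)$ is the left side of \eqref{vor} for the fraction
$b_j/c_j$ and the weight $W_j(x)=V(x)e((\alpha_j-b_j/c_j)Xx)$. This
weight satisfies \eqref{V}, uniformly in $j$. Integration by parts and
Plancherel's theorem give, respectively,
\begin{equation}\label{W}
 \widetilde W_j(\sigma+it)\ll_{\sigma,A}\Bigl(1+\frac{|t|}Z\Bigr)^{-A},
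 \qquad
 \int_\Rr|\widetilde W_j(\tfrac12+it)|^2\Bigl(1+\frac{t^2}{Z^2}\Bigr)dt\ll1 .
\end{equation}

Fix $\eta>0$ and put $N=q^\eta(CZ)^3/X$. By \eqref{G} and \eqref{W} we
have $I_\pm(y)\ll_\sigma Z^3(y/Z^3)^{1-\sigma}$. For $\sigma\ge2$, the
terms of \eqref{vor} with $m^2n>N$ therefore contribute
\[
 \ll_\sigma C^2Z^3Nq^{-\eta(\sigma-1)}
 \sum_{m,n\ge1}\frac{|\lambda(n,m)|}{(m^2n)^2}.
\]
The series converges by \eqref{RS}, so this is $O_\eta(1)$ once $\sigma$
is large enough. In the remaining terms take $\sigma=1/2$, where
$G_\pm\ll1$. We get
\[
 F(\alpha_j)\ll1+X^{1/2}\sum_\pm\int_\Rr
 |\widetilde W_j(\tfrac12+it)|\,\Phi_j^\pm(t)\,dt,
\]
where
\[
 \Phi_j^\pm(t)=\sum_{m\mid c_j}\frac1{\sqrt{c_j}}
 \Bigl|\sum_{n\le N/m^2}\frac{\lambda(n,m)}{n^{1/2+it}}
 S\Bigl(\pm\bar b_j,n;\frac{c_j}m\Bigr)\Bigr| .
\]
By Cauchy--Schwarz and \eqref{W},
\begin{equation}\label{sep}
 \sum_j|F(\alpha_j)|^2\ll J+X\sum_\pm\int_\Rr
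 \sum_j\Phi_j^\pm(t)^2\,\frac{dt}{1+t^2/Z^2}.
\end{equation}
Since $\tau(c_j)\prec1$, Cauchy--Schwarz also gives
\[
 \sum_j\Phi_j^\pm(t)^2\prec\sum_{m\ge1}\frac1m
 \sum_{j:\,m\mid c_j}\frac1{c_j/m}
 \Bigl|\sum_{n\le N/m^2}\frac{\lambda(n,m)}{n^{1/2+it}}
 S\Bigl(\pm\bar b_j,n;\frac{c_j}m\Bigr)\Bigr|^2 .
\]
For fixed $m$, the reduced fractions $\pm\bar b_j/(c_j/m)$ take each
value modulo $1$ at most $m$ times. Split them into at most $m$ families
without repetitions, of total size at most $J$, and apply
Lemma~\ref{sieve} to each family. With \eqref{RS}, this yields
\[
 \sum_j\Phi_j^\pm(t)^2\prec\sum_{m^2n\le N}
 \Bigl(m\cdot\frac N{m^2}+JD^{1/2}\Bigr)\frac{|\lambda(n,m)|^2}{mn}
 \prec N+JD^{1/2},
\]
uniformly in $t$. So \eqref{sep} is $\prec XZ(N+JD^{1/2})$. As $\eta$ is
arbitrary, the proposition follows.
\end{proof}

\section{Finding a common factor}

For positive integers $P,L$ with $2PL<q$, let
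\[
 \mcA=\{\,p\bar l\bmod q\ :\ 1\le p\le P,\ \ L<l\le2L,\ \ (p,l)=1\,\}
 \subset\Fqt .
\]
Here $p$ and $l$ need not be prime. Distinct pairs give distinct
residues, since $2PL<q$. A prime $\varpi$ divides both entries of at most
$2PL/\varpi^2$ pairs in this range, and $\sum_\varpi\varpi^{-2}<0.46$.
Hence $|\mcA|\ge PL/20$.

\begin{lemma}\label{dilate}
Fix $\delta>0$ and let $q$ be a sufficiently large prime. Let $P,L,R$ be
positive integers with $PL\le R<q/2$, and let $E\subset\Fqt$ satisfy
$|E|PLR\ge q^{2+\delta}$. Then there is an integer $r\in(R,2R]$ with
$|rE\cap\mcA|\ge q/R$.
\end{lemma}

\begin{proof}
Put $Y=|E|PLR$ and $\beta(h)=\sum_{R<r\le2R}e(-hr/q)$. For $0<|h|<q/2$ we
have $|\beta(h)|\le\min(R,q/(2|h|))$. By orthogonality,
\[
 \sum_{R<r\le2R}|rE\cap\mcA|
 =\frac1q\sum_{a\in E}\sum_{x\in\mcA}\sum_{|h|<q/2}
 \beta(h)e\Bigl(\frac{hx\bar a}q\Bigr)
 =\frac{R|E||\mcA|}q+\Delta,
\]
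where $\Delta$ collects the terms with $h\ne0$. Apply Cauchy--Schwarz to
the sum over $a$, and extend $\bar a$ to all residues modulo $q$. This
gives
\[
 |\Delta|^2\le\frac{|E|}q\sum_{hpl'\equiv h'p'l\ (\mathrm{mod}\ q)}
 |\beta(h)\beta(h')|,
\]
with $0<|h|,|h'|<q/2$, $1\le p,p'\le P$ and $L<l,l'\le2L$.

Fix $h,p,l'$. The integer $n=h'p'l$ lies in a fixed class modulo $q$ and
satisfies $0<|n|\le qPL$. By the divisor bound, each such $n$ comes from
$\prec1$ triples $(h',p',l)$, and for these
$|\beta(h')|\le\min(R,qPL/|n|)$. At most two values of $n$ have $|n|<q$.
So the sum of $|\beta(h')|$ over $h',p',l$ is $\prec R+PL\ll R$. The sum
of $|\beta(h)|$ over $h,p,l'$ is $\prec qPL$. Therefore
$|\Delta|^2\prec Y$.

Since $Y\ge q^{2+\delta}$, we conclude that for large $q$
\[
 \sum_{R<r\le2R}|rE\cap\mcA|\ge\frac Y{20q}-O\bigl(q^{\delta/4}Y^{1/2}\bigr)
 \ge\frac Y{40q}\ge q .
\]
One of the $R$ terms on the left is thus at least $q/R$.
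\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\delta>0$. We may assume that $q$ is large in terms of $\delta$. Let
$f_1\ge\dots\ge f_{q-1}$ be the numbers $|F(a/q)|$, $a\in\Fqt$, in
decreasing order. We claim that
\begin{equation}\label{claim}
 kf_k\prec Zq^{5/6+2\delta}X^{3/4}\qquad(1\le k<q).
\end{equation}
Dividing by $k$ and summing then proves \eqref{L1}, since $\delta$ is
arbitrary and $F(0)\prec X\le q^{1/2}X^{3/4}$.

Given $k$, define $M\ge1$ by $kM^2=q^{1+2\delta}$. If $M>q^{1/3}/4$, then
$k\ll q^{1/3+2\delta}$, and \eqref{claim} follows from the trivial bound
$f_k\prec X\le q^{1/2}X^{3/4}$. So assume $M\le q^{1/3}/4$, and put
\[
 P_0=Mq(Z/X)^{1/2},\qquad L_0=X^{1/2}q^{-2/3},\qquad
 R_0=Mq^{2/3}Z^{-1/2}.
\]
By the hypotheses on $X$ and $Z$, these numbers are at least $1$, and
\[
 P_0L_0=Mq^{1/3}Z^{1/2}\le R_0\le\frac q4,\qquad
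 kP_0L_0R_0=q^{2+2\delta},\qquad \frac{P_0}{qR_0L_0}=\frac ZX .
\]
Let $P,L,R$ be their integer parts, and let $E\subset\Fqt$ be a set of
$k$ residues with $|F(a/q)|\ge f_k$. Lemma~\ref{dilate} gives an integer
$r\in(R,2R]$ and $J\ge q/R_0$ elements $a\in E$ with $ra\in\mcA$.

For each of these $a$ there are integers $b,p,l$ with $arl-p=bq$,
$1\le p\le P_0$ and $L_0<l\le2L_0$. Since $R_0<r\le2R_0$,
\[
 \Bigl|\frac aq-\frac b{rl}\Bigr|=\frac p{qrl}\le\frac ZX<\frac1{2q}.
\]
In particular, the $J$ fractions $b/(rl)$ are distinct modulo $1$. Write
them in lowest terms. Each denominator divides the corresponding $rl$.
Because $r$ is the same for all of them, the least common multiple of two
denominators divides $rll'$. So Proposition~\ref{prop} applies with
\[
 C=4R_0L_0=4M(X/Z)^{1/2},\qquad D=8R_0L_0^2\le8MXq^{-2/3}.
\]
After division by $J$, it gives
\[
 f_k^2\prec\frac{Z^4C^3R_0}q+ZXD^{1/2}
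 \ll\bigl(Z^2M^4+ZM^{1/2}\bigr)X^{3/2}q^{-1/3}.
\]
Hence $kf_k\prec kM^2ZX^{3/4}q^{-1/6}$, which is \eqref{claim}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By the approximate functional equation \cite[\S5.2]{IK} and a smooth
partition of unity, it suffices to bound $X^{-1/2}|S_V(\chi,X)|$ for
$X\le q^{3/2+\eps}$ and $V$ satisfying \eqref{V} with $Z=1$. For
$X<q^{4/3}$ the trivial bound is $\prec q^{2/3}$. Otherwise \eqref{new}
and $\|\widehat\chi\|_\infty=1$ give
$\prec q^{1/3}X^{1/4}\le q^{17/24+\eps}$, and $17/24=3/4-1/24$.
\end{proof}

\end{document}
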